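# The corona theorem fails for plane domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every Riemann surface $M$ there are a bounded domain $\Omega\subset\mathbb C$, a holomorphic surjection $\Omega\to M$, and a norm-one $H^\infty(M)$-module projection of $H^\infty(\Omega)$ onto $H^\infty(M)$. It follows that the corona theorem fails for some bounded plane domain. It also follows that the corona constants of finitely connected plane domains have no bound independent of the connectivity.

## 1. Introduction

Riemann surfaces are assumed connected. We write $H^\infty(X)$ for the algebra of bounded holomorphic functions on $X$, with the supremum norm. The *corona theorem holds on $X$* if, whenever $f_1,\dots,f_n\in H^\infty(X)$ satisfy $\inf_X\max_j|f_j|>0$, there are $g_j\in H^\infty(X)$ with $\sum f_jg_j=1$. Equivalently, the point evaluations are dense in the maximal ideal space.

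### Previous results

Carleson [C1] proved the corona theorem for the disc in 1962. It was later proved for:

- finite bordered surfaces (Alling [A], Stout [S], Forelli [F]);
- certain infinitely connected plane domains (Behrens [Be], Gamelin [G1]);
- complements of homogeneous subsets of $\mathbb R$ (Carleson [C2]; see also Jones–Marshall [JM]), and then all Denjoy domains (Garnett–Jones [GJ]);
- domains whose boundary lies in a sufficiently smooth curve (Moore [M], Enríquez-Salamanca–González [EG]);
- complements of certain square Cantor sets (Handy [H]) and of homogeneous subsets of Lipschitz graphs (NewDelman [N]);
- coverings of bordered surfaces, and of Carathéodory hyperbolic surfaces of finite type (Brudnyi [B1, B2]).

Cole constructed a Riemann surface on which the theorem fails [G2, Ch. 4]. Further examples are due to Barrett–Diller [BD] and Lárusson [L], among others. These examples are all non-planar.

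For plane domains, Gamelin [G1] reduced the problem to finding bounds for the solutions that do not depend on the connectivity. Behrens [Be] showed that if there is a planar counterexample, then there is one obtained from the punctured disc by deleting discs that cluster only at the origin. The problem itself has remained open; see [X] for a statement from November 2026.

### New results

**Theorem A.** *For every Riemann surface $M$ there are a bounded domain $\Omega\subset\mathbb C$, a surjective holomorphic map $\pi:\Omega\to M$, and a linear operator $E:H^\infty(\Omega)\to H^\infty(M)$ such that*
$$\|E\|=1,\qquad E1=1,\qquad E\big((f\circ\pi)\,g\big)=f\cdot Eg$$
*for all $f\in H^\infty(M)$ and $g\in H^\infty(\Omega)$.*

**Theorem B.**

1. *There are a bounded domain $\Omega\subset\mathbb C$ and $f_1,f_2\in H^\infty(\Omega)$ with $\inf_\Omega(|f_1|+|f_2|)>0$ such that $f_1g_1+f_2g_2=1$ has no solution in $H^\infty(\Omega)$.*
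2. *Let $0<\delta<1$ and $C<\infty$. There are a bounded finitely connected plane domain with smooth boundary, and functions $f_1,f_2$ holomorphic near its closure with $\delta\le\max(|f_1|,|f_2|)\le1$, such that every holomorphic solution of $f_1g_1+f_2g_2=1$ has $\max_j\|g_j\|>C$.*
3. *For every $n\ge2$ there are a bounded plane domain $\Omega$ and $F\in H^\infty(\Omega)^n$ such that $F(\Omega)$ is a closed complex curve in the open unit ball $\mathbb B_n$, while the joint spectrum of $F$ is all of $\overline{\mathbb B}_n$.*

### Method

Our construction of $E$ resembles an idea of Brudnyi's paper [B2] and its predecessor [B1]. There a bounded function on a covering is viewed as a function on the base with values in $\ell^\infty(\text{fibre})$. The corona problem is then transferred by means of fibre weights that are holomorphic in the base point and have $\ell^1$ norm bounded independently of the covering. The use of module projections for this purpose goes back to Forelli [F].

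In those papers the covering is given, and the weights yield a positive theorem. Here we design a planar surface over $M$ so that approximate weights of norm one exist, and we use them to lift the *failure* of the corona theorem.

The main step is Proposition 2. It produces plane domains on which no bounded holomorphic function can distinguish, on average, between certain disjoint families of sheets of a polynomial. This is an averaged, planar analogue of Myrberg's phenomenon. Planar pieces attached to these sheets behave as if they were glued to each other, which allows a plane domain to imitate handles.

### Quoted results

Besides textbook function theory, including Runge's theorem and uniformization, we use three facts.

**(F)** Let $K$ be a finite union of disjoint closed discs, and let $G$ be the Green function of its complement with pole at $\infty$. The Fekete polynomials $F_k$ of $K$ have all their zeros in $K$, and $k^{-1}\log|F_k|\to G+\log\operatorname{cap}K$ locally uniformly on $\mathbb C\setminus K$ [R, §5.5].

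**(K)** A Riemann surface that is an increasing union of planar subdomains is biholomorphic to a domain in $\widehat{\mathbb C}$ (Koebe; see [AS, Ch. III]).

**(L)** For each $n\ge2$ there is a connected closed one-dimensional complex submanifold $M\subset\mathbb B_n$ such that, for every $p\in\mathbb B_n\setminus M$, the functions $z_1-p_1,\dots,z_n-p_n$ generate a proper ideal of $H^\infty(M)$ [L, Theorem 4.2 and its proof].

Fact (L) is used only for parts 1 and 3 of Theorem B.

We write $D(a,r)$ for an open disc and $D_r=D(0,r)$. An affine map is a map $z\mapsto az+b$ with $a\ne0$.

## 2. Marked polynomials

For a nonconstant polynomial $P$ put
$$U_P=\{z\in\mathbb C:|P(z)|>1\}\cup\{\infty\}.$$
By the maximum principle, $U_P$ is connected. For $n\ge0$ let $A_n(P)$ be the space of functions of the form
$$g=\sum_{k=0}^{n-1}a_kP^{-k}+P^{-n}u,\qquad a_k\in\mathbb C,\quad u\in H^\infty(U_P).\tag{1}$$
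In particular $A_0(P)=H^\infty(U_P)$.

**Lemma 1.** *If $\|g\|\le1$ in (1), then $|a_k|\le2^k$ and $\|u\|\le2^n$.*

*Proof.* Put $g_0=g$ and $g_{k+1}=P(g_k-a_k)$ for $k<n$. By (1) these functions are holomorphic on $U_P$, with $a_k=g_k(\infty)$ and $g_n=u$. Since $|P|=1$ on $\partial U_P$, the maximum principle gives $\|g_{k+1}\|\le2\|g_k\|$. ∎

A *sheet* of $P$ is a function $\sigma$ on $\overline D_4$, holomorphic in a neighbourhood of $\overline D_4$, with $P(\sigma(w))=w$. Distinct sheets have disjoint images. Indeed, if $\sigma(w)=\tilde\sigma(\tilde w)$, then $w=\tilde w$ and $P$ is injective near $\sigma(w)$, so $\sigma=\tilde\sigma$.

An *$m$-marking* of $P$ is a tuple $\mu=(\mu_1,\dots,\mu_m)$ of probability measures on the finite set of sheets, with **pairwise disjoint supports**. For $g\in H^\infty(U_P)$ define
$$S_ig(w)=\sum_\sigma\mu_i(\sigma)\,g(\sigma(w)),\qquad 1<|w|<4,$$
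and
$$\operatorname{def}(g)=\inf_q\ \max_{1\le i\le m}\ \max_{|w|=3}\,|S_ig(w)-q(1/w)|,$$
where $q$ runs over all polynomials. Finally put
$$\delta_n(P,\mu)=\sup\{\operatorname{def}(g):g\in A_n(P),\ \|g\|\le1\}.$$

**Proposition 2.** *For every $m\ge1$ and $\varepsilon>0$ there is a polynomial $P$ with an $m$-marking $\mu$ such that $\delta_0(P,\mu)<\varepsilon$.*

Fix $m$, and let $\Delta_n$ be the infimum of $\delta_n(P,\mu)$ over all $m$-marked polynomials. Such polynomials exist, since $z^m-5$ has $m$ sheets. If $g$ is as in (1) and $\|g\|\le1$, then
$$g(\sigma(w))=\sum_{k<n}a_kw^{-k}+w^{-n}u(\sigma(w))$$
for every sheet $\sigma$. Lemma 1 therefore gives
$$\Delta_n\le(2/3)^n.\tag{2}$$
So Proposition 2 follows once we prove that
$$\Delta_n\le\Delta_{n+1}\qquad(n\ge0).\tag{3}$$

To prove (3), we replace $P$ by a polynomial $Q$ that contains many small approximate copies of $P$. Averaging a function of $A_n(Q)$ over these copies will give, in the limit, a function of $A_{n+1}(P)$.

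## 3. Two constructions

The first lemma finds discs around which every bounded holomorphic function has small Laurent coefficients on average. Its proof is the usual orthogonality argument for a bounded martingale.

**Lemma 3.** *Let $d\in\mathbb N$ and $r,\eta>0$. There are finitely many affine maps $\chi_\alpha$, and weights $\lambda_\alpha>0$ with $\sum\lambda_\alpha=1$, such that the discs $\chi_\alpha(\overline D_{2r})$ are pairwise disjoint and*
$$\sum_\alpha\lambda_\alpha\left|\oint_{|z|=2r}u(\chi_\alpha(z))\,z^{j-1}\,dz\right|\le\eta\|u\|\qquad(1\le j\le d)\tag{4}$$
*for every bounded holomorphic function $u$ on $\widehat{\mathbb C}\setminus\bigcup_\alpha\chi_\alpha(\overline D_r)$.*

*Proof.* By rescaling and changing $\eta$, we may assume $r=1$. Choose $N\ge2$ with $2\pi3^d\sqrt{11/N}<\eta$. Let $\zeta_1,\dots,\zeta_N$ be equally spaced points on $|z|=3$. Fix $0<\rho<1$ such that the discs $D(\zeta_\ell,\rho)$ are disjoint.

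For $0<\varepsilon<\rho/10$ put $\chi_\ell(z)=\zeta_\ell+\varepsilon z$. For a word $\alpha=\ell_1\dots\ell_k$ of length $|\alpha|=k$ put $\chi_\alpha=\chi_{\ell_1}\circ\dots\circ\chi_{\ell_k}$, with $\chi_\emptyset$ the identity. Our family consists of the words with $0\le|\alpha|<N$, and the weights are $\lambda_\alpha=N^{-|\alpha|-1}$. They sum to $1$.

We have
$$\chi_\ell(\overline D_4)\subset\chi_\ell(D_{\rho/\varepsilon})=D(\zeta_\ell,\rho)\subset\{2<|z|<4\}.$$
These inclusions show that the discs $\chi_\alpha(\overline D_2)$ are pairwise disjoint. They also show that, for $u$ as in the statement and every word with $|\alpha|\le N$, the function $u\circ\chi_\alpha$ is holomorphic on
$$\{1<|z|<\rho/\varepsilon\}\setminus\bigcup_\ell\overline{D(\zeta_\ell,4\varepsilon)}.$$

We claim that (4) holds when $\varepsilon$ is small. Suppose not. Then it fails, for one fixed $j$, for functions $u_\varepsilon$ of norm $1$ along a sequence $\varepsilon\to0$. Pass to a subsequence such that, for each $|\alpha|\le N$, the functions $u_\varepsilon\circ\chi_\alpha$ converge locally uniformly on $\{|z|>1\}\setminus\{\zeta_1,\dots,\zeta_N\}$. The limit is bounded by $1$. It therefore extends to a holomorphic function
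$$v_\alpha(z)=\sum_{k\ge0}c_{\alpha,k}z^{-k}\quad\text{on }\{|z|>1\}\cup\{\infty\}.$$

Let $|\alpha|<N$. The means of $u_\varepsilon\circ\chi_\alpha$ over the circles $|z-\zeta_\ell|=\rho/2$ and $|z-\zeta_\ell|=5\varepsilon$ are equal. The second is the mean of $u_\varepsilon\circ\chi_{\alpha\ell}$ over $|z|=5$. In the limit we obtain
$$v_\alpha(\zeta_\ell)=v_{\alpha\ell}(\infty).$$

Cauchy's estimate gives $|v_\alpha'|\le1/2$ on $|z|=3$. Hence $\theta\mapsto|v_\alpha(3e^{\mathrm i\theta})|^2$ is $3$-Lipschitz, and its mean differs from its average over the points $\zeta_\ell$ by at most $10/N$. By Parseval's identity,
$$\frac1N\sum_{\ell=1}^N|v_{\alpha\ell}(\infty)|^2-|v_\alpha(\infty)|^2\ \ge\ 9^{-j}|c_{\alpha,j}|^2-\frac{10}N.$$
Multiply by $\lambda_\alpha$ and sum over $|\alpha|<N$. The left side telescopes to at most $1/N$. Thus $\sum\lambda_\alpha|c_{\alpha,j}|^2\le9^j\cdot11/N$.

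The left side of (4) for $u_\varepsilon$ converges to $2\pi\sum\lambda_\alpha|c_{\alpha,j}|$. By Cauchy–Schwarz this is at most $2\pi3^d\sqrt{11/N}<\eta$, a contradiction. ∎

The second lemma puts a copy of $P$ in each disc. This creates additional holes in $U_Q$ around each copy, but their total perimeter is small.

**Lemma 4.** *Let $P$ be a nonconstant polynomial, and let $R,b>0$ satisfy $|P(z)|\ge b+2$ for $|z|\ge R$. Let $\chi_\alpha$ be finitely many affine maps such that the discs $\chi_\alpha(\overline D_{2R})$ are pairwise disjoint, and let $0<\eta\le1$. Then there is a nonconstant polynomial $Q$ such that:*

*(a) $|Q\circ\chi_\alpha-P|<\eta$ on $\overline D_R$ for each $\alpha$;*

*(b) $|Q|>1$ outside $\bigcup_\alpha\chi_\alpha(D_{2R})$;*

*(c) for each $\alpha$, the set*
$$H_\alpha=\{z:R\le|z|\le2R,\ |Q(\chi_\alpha(z))|\le1\}$$
*lies in $\{R<|z|<2R\}$, the derivative of $Q\circ\chi_\alpha$ does not vanish on $\partial H_\alpha$, and $\operatorname{length}(\partial H_\alpha)<7R/b$.*

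*Proof.* **Step 1: an auxiliary lemniscate.** This step is Hilbert's lemniscate theorem with control of the length.

Let $K=\bigcup\chi_\alpha(\overline D_R)$, and let $G$ be as in (F). Each function $h=G\circ\chi_\alpha$ vanishes on $|z|=R$, extends harmonically across this circle, and has positive radial derivative there. So there is $R_2\in(R,1.05R)$ such that all these functions satisfy, in polar coordinates on $R\le|z|\le R_2$,
$$\partial_rh>0,\qquad|\partial_\theta h|<\tfrac1{10}\,r\,\partial_rh.\tag{5}$$
Choose $s>0$ and $R_1\in(R,R_2)$ such that, for all $\alpha$, we have $G\circ\chi_\alpha<s$ on $|z|=R_1$ and $G\circ\chi_\alpha>s$ on $|z|=R_2$.

Put $W=F_k/(e^s\operatorname{cap}K)^k$. By (F), the harmonic functions $k^{-1}\log|W\circ\chi_\alpha|$ converge to $G\circ\chi_\alpha-s$ in $C^1$ on $R_1\le|z|\le R_2$. Fix $k$ so large that they satisfy (5) there, are negative on the inner circle, and are positive on the outer circle.

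In this annulus, $\{|W\circ\chi_\alpha|=1\}$ is then a smooth curve $\Gamma_\alpha$ of the form $r=r(\theta)$ with $|r'|\le r/10$. Hence
$$\operatorname{length}(\Gamma_\alpha)<7R,\qquad (W\circ\chi_\alpha)'\ne0\ \text{ on }\Gamma_\alpha.$$
By the maximum principle, $|W|<1$ inside the curves $\chi_\alpha(\Gamma_\alpha)$. Since the zeros of $W$ lie in $K$, the same principle applied to $1/W$ gives $|W|>1$ in their common exterior.

**Step 2: definition of $Q$.** By Runge's theorem there is a polynomial $\varphi$ with $|\varphi\circ\chi_\alpha-P|<\eta/2$ on $\overline D_{2R}$ for every $\alpha$. Put
$$Q=\varphi+W^\nu,$$
where $\nu$ is a large integer. Since $|W|<1$ on $K$, (a) holds for large $\nu$. Outside $\bigcup\chi_\alpha(D_{2R})$ we have $\inf|W|>1$, and $|\varphi|$ is bounded by a fixed power of $|W|$. So (b) also holds for large $\nu$.

**Step 3: proof of (c).** Fix $\alpha$. From now on write $Q,\varphi,W$ for their compositions with $\chi_\alpha$, and write $H,\Gamma$ for $H_\alpha,\Gamma_\alpha$.

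On the annulus $R\le|z|\le2R$ we have $|\varphi|\ge b+1$. As $\nu\to\infty$, $Q$ tends to $\varphi$ on the part of this annulus inside $\Gamma$, and to $\infty$ on the part outside $\Gamma$, uniformly away from $\Gamma$. So for large $\nu$ the set $H$ lies in any prescribed neighbourhood of $\Gamma$.

Use $\xi=\log W$ as a local coordinate along $\Gamma$. Cutting $\Gamma$ into finitely many arcs, we obtain closed rectangles $T_l=[-\kappa,\kappa]+\mathrm iI_l$ and holomorphic inverse branches
$$z_l:T_l\to\{R<|z|<2R\},\qquad W(z_l(\xi))=e^\xi.$$
The curves $z_l(\mathrm iI_l)$ are the chosen arcs, and the sets $z_l(T_l)$ cover a neighbourhood of $\Gamma$. Since $\sum_l\int_{I_l}|z_l'(\mathrm iy)|\,dy<7R$, we can take the arcs so short and $\kappa$ so small that
$$\sum_l|I_l|\,M_l<7R,\qquad M_l:=\max_{T_l}|z_l'|.\tag{6}$$
These choices do not depend on $\nu$.

Put $\varphi_l=\varphi\circ z_l$. For $|\tau|=1$, the equation $Q(z_l(\xi))=\tau$ reads
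$$e^{\nu\xi}=\tau-\varphi_l(\xi).\tag{7}$$
Below, $O(1)$ is uniform in $\nu$ and $\tau$. Since $|\tau-\varphi_l|\ge b$, at a solution of (7) we have $|(Q\circ z_l)'(\xi)|\ge\nu b-O(1)$. Thus for large $\nu$ we have $Q'(z_l(\xi))\ne0$ and
$$\frac1{|Q'(z_l(\xi))|}\le\frac{M_l}{\nu b-O(1)}.$$

To count the solutions, choose a branch of $\log(\tau-\varphi_l)$ on $T_l$. Its derivative is $O(1)$. Equation (7) says that
$$\Phi(\xi):=\nu\xi-\log(\tau-\varphi_l(\xi))\in2\pi\mathrm i\,\mathbb Z.$$
For large $\nu$ we have $\operatorname{Re}\Phi'>0$, so $\Phi$ is injective on the convex set $T_l$. Its imaginary part ranges over an interval of length at most $\nu|I_l|+O(1)$. Hence (7) has at most $\nu|I_l|/2\pi+O(1)$ solutions in $T_l$.

Parametrizing $\partial H$ locally by $\arg Q$, we obtain
$$\operatorname{length}(\partial H)=\int_0^{2\pi}\sum_{\substack{z\in H\\Q(z)=e^{\mathrm i\theta}}}\frac{d\theta}{|Q'(z)|}\le\sum_l\frac{\nu|I_l|+O(1)}{\nu b-O(1)}\,M_l.$$
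By (6), this is less than $7R/b$ for large $\nu$. ∎

## 4. Proof of Proposition 2

We prove (3). Fix $n$ and an $m$-marked polynomial $(P,\mu)$, and let $d=\deg P$. It suffices to show that $\Delta_n\le\delta_{n+1}(P,\mu)$. Throughout this section $R$ is a large integer, and implied constants depend only on $P$ and $n$.

**The polynomial $Q_R$.** Let $c$ be half the modulus of the leading coefficient of $P$, and put $b=cR^d$. For large $R$ we have $|P|\ge b+2$ on $|z|\ge R$.

Apply Lemma 3 with this $d$, with $r=2R$ and with $\eta=1/R$. We obtain maps $\chi_\alpha$ and weights $\lambda_\alpha$, depending on $R$, such that the discs $\chi_\alpha(\overline D_{4R})$ are disjoint. Then apply Lemma 4 with $\eta=1/R$ to obtain $Q=Q_R$.

**Its marking.** Fix $r_1>4$ such that every sheet $\sigma$ of $P$ is holomorphic near $\overline D_{r_1}$. For large $R$ we have $\sigma(\overline D_{r_1})\subset D_R$ and $r_1-1/R>4$. By (a), the function $Q\circ\chi_\alpha\circ\sigma$ differs from the identity by less than $1/R$ on $\overline D_{r_1}$. By Rouché's theorem it has a holomorphic right inverse $\beta_{\alpha,\sigma}$ on $D_{r_1-1/R}$, and
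$$|\beta_{\alpha,\sigma}(w)-w|<1/R.\tag{8}$$
Thus $\sigma_\alpha=\chi_\alpha\circ\sigma\circ\beta_{\alpha,\sigma}$ is a sheet of $Q$. Distinct pairs $(\alpha,\sigma)$ give distinct sheets, because the points $\sigma_\alpha(0)$ lie in the disjoint sets $\chi_\alpha(\sigma(D_4))$. Therefore
$$\mu_i^R(\sigma_\alpha)=\lambda_\alpha\,\mu_i(\sigma)$$
defines an $m$-marking $\mu^R$ of $Q_R$.

**Averaging over the copies.** By the definition of $\Delta_n$ there is $g_R\in A_n(Q_R)$ with
$$\|g_R\|\le1,\qquad\operatorname{def}(g_R)\ge\Delta_n-1/R,\tag{9}$$
where the defect refers to $(Q_R,\mu^R)$. By Lemma 1,
$$g_R=\sum_{k<n}a_{k,R}\,Q_R^{-k}+Q_R^{-n}u_R,\qquad|a_{k,R}|\le2^k,\quad\|u_R\|\le2^n.$$
By (a), the functions
$$\tilde g_R=\sum_\alpha\lambda_\alpha\,g_R\circ\chi_\alpha,\qquad\tilde u_R=\sum_\alpha\lambda_\alpha\,u_R\circ\chi_\alpha$$
are holomorphic near $X_R=\{|z|\le R,\ |P(z)|\ge1+1/R\}$. They are bounded by $1$ and $2^n$ respectively. The interiors of the sets $X_R$ exhaust $U_P\setminus\{\infty\}$.

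Pass to a subsequence such that $a_{k,R}\to a_k$, and such that $\tilde g_R\to g$ and $\tilde u_R\to u$ locally uniformly. The singularities at $\infty$ are removable, so $g,u\in H^\infty(U_P)$ and $\|g\|\le1$. On $X_R$ we have $|(Q_R\circ\chi_\alpha)^{-k}-P^{-k}|\le k/R$ for every $\alpha$. Hence
$$g=\sum_{k<n}a_kP^{-k}+P^{-n}u.\tag{10}$$

**The gain of one order.** Let $1\le j\le d-1$. By (b) and the disjointness of the discs $\chi_\alpha(\overline D_{4R})$, the function $u_R\circ\chi_\alpha$ is holomorphic on $\{R\le|z|\le4R\}\setminus H_\alpha$.

Apply Cauchy's theorem on the part of this annulus where $|Q_R\circ\chi_\alpha|\ge1+\varepsilon$, and let $\varepsilon\to0$. By (c), the lengths of the level curves tend to the length of $\partial H_\alpha$. Since $H_\alpha\subset D_{2R}$, we get
$$\left|\Big(\oint_{|z|=4R}-\oint_{|z|=R}\Big)u_R(\chi_\alpha(z))\,z^{j-1}dz\right|\le2^n(2R)^{j-1}\frac{7R}{cR^d}=O(1/R).$$
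By (b), Lemma 3 applies to $u_R$. It shows that the weighted average of the integrals over $|z|=4R$ has modulus at most $2^n/R$. Therefore
$$\oint_{|z|=R}\tilde u_R(z)\,z^{j-1}dz=O(1/R).$$

Fix $R_0$ such that $|P|\ge2$ on $|z|\ge R_0$. Move the contour to $|z|=R_0$ and let $R\to\infty$. This gives
$$\oint_{|z|=R_0}u(z)\,z^{j-1}dz=0\qquad(1\le j\le d-1).$$
So $u(z)=u(\infty)+O(|z|^{-d})$ as $z\to\infty$, and hence $P\cdot(u-u(\infty))\in H^\infty(U_P)$. Together with (10), this proves that
$$g\in A_{n+1}(P).$$

**Comparison of the defects.** Each function $g_R\circ\chi_\alpha\circ\sigma$ is holomorphic and bounded by $1$ on $2<|w|<4$. By (8) and Cauchy's estimate, we have uniformly on $|w|=3$
$$\sum_{\alpha,\sigma}\mu_i^R(\sigma_\alpha)\,g_R(\sigma_\alpha(w))=\sum_\sigma\mu_i(\sigma)\,\tilde g_R(\sigma(w))+O(1/R)\longrightarrow S_ig(w).$$
Hence $\operatorname{def}(g_R)\to\operatorname{def}(g)$, where the last defect refers to $(P,\mu)$. By (9),
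$$\Delta_n\le\operatorname{def}(g)\le\delta_{n+1}(P,\mu).$$
This proves (3). By (2), $\Delta_0\le(2/3)^n$ for every $n$, so $\Delta_0=0$. ∎

## 5. Proof of Theorem A

### The pieces

Choose a coordinate disc $O\subset M$ with a biholomorphic coordinate $t:O\to D_2$. Let $\widetilde M$ be the universal cover of $M$, and fix a lift $\widetilde O$ of $O$. The deck group is countable. List its elements as $\gamma_1,\gamma_2,\dots$, with repetitions allowed. We use three kinds of pieces.

*Cyclic covers.* Let $Y_i=\widetilde M/\langle\gamma_i\rangle$, with covering map $p_i:Y_i\to M$. The fundamental group of $Y_i$ is cyclic, so by uniformization $Y_i$ is biholomorphic to a domain in $\widehat{\mathbb C}$. The image $O_i\subset Y_i$ of $\widetilde O$ is mapped biholomorphically onto $O$, and we use $t$ as a coordinate on it. Put
$$Y_i'=Y_i\setminus\{y\in O_i:|t(y)|\le1/4\}.$$
We call the annulus $\{1/4<|t|<1\}\subset O_i$ the *collar* of $Y_i'$.

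*Links.* Let $L=\{s\in\mathbb C:|s^2+3/2|<2\}$, and map it to $O$ by $t=s^2+3/2$. This is a connected double cover, branched only over $t=3/2$. So the domain $L'=L\setminus\{|t|\le1/4\}$ has two collars lying over $\{1/4<|t|<1\}$.

*Lemniscate domains.* For each $k\ge1$, use Proposition 2 to choose a polynomial $P_k$ with a $(k+2)$-marking $\mu^k$ such that
$$\delta_0(P_k,\mu^k)<1/k.\tag{11}$$
Map $U_{P_k}$ to $O$ by $t=1/P_k$. Choose sheets $\sigma_k^-\in\operatorname{supp}\mu^k_{k+1}$ and $\sigma_k^+\in\operatorname{supp}\mu^k_{k+2}$.

### The domain

To *attach* a collar to a sheet $\sigma$ of $P_k$ means to identify the point of the collar with coordinate $t$ with the point $\sigma(1/t)\in U_{P_k}$. This identification respects the maps to $M$.

Start from the disjoint union of the $U_{P_k}$, and make the following attachments for every $k$.

- For each $i\le k$ and each $\sigma\in\operatorname{supp}\mu_i^k$, attach a separate copy of $Y_i'$ to $\sigma$. Write $y_{k,\sigma}$ for the point of this copy that corresponds to $y\in Y_i'$.
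- Attach a copy of $L'$ by one collar to $\sigma_k^+$, and by the other collar to $\sigma_{k+1}^-$.

The supports in each marking are disjoint, so no sheet is used twice. The sheet $\sigma_1^-$ is not used at all.

Call the resulting connected space $\Omega$. The maps of the pieces to $M$ fit together to a map $\pi:\Omega\to M$. It is onto, because $U_{P_1}$ covers $\{|t|<1\}$ and $Y_1'$ covers the rest of $M$.

We check that $\Omega$ is a plane domain. Regard each piece as a domain in its own Riemann sphere. An attachment is then part of an ordinary connected sum of two spheres. One removes the closed disc $\sigma(\overline D_1)$ from the first sphere and the closed disc $\{|t|\le1/4\}$ from the second, and identifies the adjacent annuli by $w=1/t$.

On any one sphere, the discs used for different attachments, together with their annuli, have disjoint closures. The graph of attachments is a tree. So the union of the pieces in any finite subtree is a domain in a compact Riemann surface of genus zero. It follows that $\Omega$ is a Riemann surface, that it is an increasing union of planar subdomains, and that $\pi$ is holomorphic.

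The same argument applies to the larger surface obtained by filling in the unused disc $\sigma_1^-(\overline D_1)$. By (K), this larger surface embeds in $\widehat{\mathbb C}$. Sending $\sigma_1^-(0)$ to $\infty$ realizes $\Omega$ as a bounded domain in $\mathbb C$.

### The projection

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For $g\in H^\infty(\Omega)$, $y\in Y_i'$ and $k\ge i$, put
$$G_{k,i}(y)=\sum_\sigma\mu_i^k(\sigma)\,g(y_{k,\sigma}),\qquad G_i(y)=\lim_{k\to\mathcal U}G_{k,i}(y).\tag{12}$$
Each $G_{k,i}(y)$ is an average of values of $g$ on the fibre $\pi^{-1}(p_i(y))$. The functions $G_{k,i}$ are holomorphic and bounded by $\|g\|$. So the limit is locally uniform, and $G_i$ is holomorphic on $Y_i'$ with $\|G_i\|\le\|g\|$.

On the collar of $Y_i'$ we have $G_{k,i}(t)=S_i(g|_{U_{P_k}})(1/t)$, where $S_i$ refers to $(P_k,\mu^k)$. By (11) there is a polynomial $q_k$, independent of $i$, such that
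$$|G_{k,i}(t)-q_k(t)|\le\|g\|/k\qquad(|t|=1/3,\ \ i\le k).$$
Consequently all the $G_i$ restrict to the same function on the circle $|t|=1/3$, and this function is a uniform limit of polynomials in $t$. The Laurent series of the $G_i$ in their collars therefore coincide and contain no negative powers of $t$.

So each $G_i$ extends holomorphically to $Y_i$, and its Taylor series at the centre of $O_i$ does not depend on $i$. By the maximum principle, the extension is still bounded by $\|g\|$.

Lift the extended functions $G_i$ to $\widetilde M$. The lifts agree near the centre of $\widetilde O$, so they are all the same function. This function is invariant under each $\gamma_i$, because it is the lift of $G_i$. It therefore descends to a function $Eg\in H^\infty(M)$, with
$$(Eg)\circ p_i=G_i,\qquad\|Eg\|\le\|g\|.$$

By (12), $E$ is linear and $E1=1$. Since $\pi(y_{k,\sigma})=p_i(y)$, replacing $g$ by $(f\circ\pi)g$ multiplies $G_i$ by $f\circ p_i$. Hence $E((f\circ\pi)g)=f\cdot Eg$. ∎

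## 6. Proof of Theorem B

Let $M,\Omega,\pi,E$ be as in Theorem A. For $f_j\in H^\infty(M)$ and $g_j\in H^\infty(\Omega)$,
$$\sum_j(f_j\circ\pi)\,g_j=1\quad\Longrightarrow\quad\sum_jf_j\,Eg_j=1,\qquad\|Eg_j\|\le\|g_j\|.\tag{13}$$

**Parts 1 and 3.** Take $M\subset\mathbb B_n$ as in (L), and let $F=\pi:\Omega\to M\subset\mathbb C^n$. Let $p\in\mathbb B_n\setminus M$. Since $M$ is closed in $\mathbb B_n$, we have $\inf_\Omega|F-p|>0$. By (L) and (13), the functions $F_j-p_j$ generate a proper ideal of $H^\infty(\Omega)$. With $n=2$ this proves part 1.

For any $n$, the joint spectrum of $F$ is closed and contains $\mathbb B_n\setminus M$, so it contains $\overline{\mathbb B}_n$. Conversely, every character $\phi$ satisfies $|\sum c_j\phi(F_j)|\le\|\sum c_jF_j\|\le|c|$ for all $c\in\mathbb C^n$. So the joint spectrum lies in $\overline{\mathbb B}_n$. This proves part 3.

**Part 2.** We use an elementary form of Cole's example, in the spirit of a simplification due to Rosay. Fix $r\in(\delta,1)$, and choose $n$ with $r^{-n}-1>C$. The Blaschke product
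$$B(z)=\frac{z^n-r^n}{1-r^nz^n}$$
has simple zeros, all on $|z|=r$. Choose $N$ so large that $|B|^{1/N}\ge\delta$ on $\overline D_\delta$. Then
$$M=\{(z,w)\in D_1\times D_1:w^N=B(z)\}$$
is a smooth connected Riemann surface on which $\delta\le\max(|z|,|w|)\le1$.

Suppose that $zh_1+wh_2=1$ with $h_1,h_2\in H^\infty(M)$. Define
$$a(z)=\frac zN\sum_{w^N=B(z)}h_1(z,w),$$
counting roots with multiplicity. This function is holomorphic on $D_1$ and bounded by $\|h_1\|$. It vanishes at $0$ and equals $1$ at the zeros of $B$. Hence $|1-a|\le(1+\|h_1\|)\,|B|$. Evaluating at $0$ gives $\|h_1\|\ge r^{-n}-1>C$.

Apply Theorem A to this $M$, and put $f_1=z\circ\pi$ and $f_2=w\circ\pi$. By (13), the equation $f_1g_1+f_2g_2=1$ has no holomorphic solution on $\Omega$ with $\max_j\|g_j\|\le C$.

Exhaust $\Omega$ by relatively compact subdomains with smooth boundary. Each of them is finitely connected. If each carried a solution bounded by $C$, Montel's theorem would give such a solution on $\Omega$. So one of these subdomains has the required property. ∎
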